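\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\mc}{\mathcal}

\title[Consecutive sums of two squares]{Equidistribution of consecutive sums of two squares in the optimal range of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kimmel and Kuperberg showed that two constant runs of reduced classes, to an odd squarefree modulus, occur with positive density among consecutive sums of two squares. We prove an asymptotic formula for every pattern to every fixed modulus, and we determine how fast the modulus may grow. For $M\ge2$, the residues modulo $q$ of $M$ consecutive sums of two squares up to $x$ approach the expected product law in total variation if and only if $q=o(\sqrt{\log x})$. The main step is a proof of the quantitative $k$-tuples conjecture for sums of two squares for almost all shifts of the size of the average gap.
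\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Although the primes are equidistributed among the reduced classes to a fixed modulus, little has been proved about the classes occupied by several consecutive primes. Constant patterns occur infinitely often by work of Shiu \cite{Sh}, and with positive density by work of Maynard \cite{Ma}; see \cite{La} for other patterns. The expected equidistribution, discussed in \cite{LOS}, is open. Here we solve the corresponding problem for sums of two squares.

Write $\E=\{E_1<E_2<\cdots\}$ for the positive sums of two squares and $N(x)$ for their counting function. By Landau's theorem, the average gap $L=x/N(x)$ is asymptotic to a constant times $\sqrt{\log x}$. Given classes $\mathbf a=[a_1,\dots,a_M]$ modulo $q$, put
\[
N(x;q,\mathbf a)=\#\{E_n\le x: E_{n+i-1}\equiv a_i \bmod q\text{ for }1\le i\le M\}.
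\]
For each prime $p$, condition Haar measure on $\Z_p$ on the set of sums of two squares in $\Z_p$, and let $\delta$ be the product of these probability measures. Let $\delta_q(a)$ be the measure of the class $a\bmod q$, and put $\beta_q(a)=q\delta_q(a)$. Then $\delta_q(a)>0$ exactly when $u^2+v^2\equiv a\bmod q$ is soluble, in which case $a$ is called \emph{admissible}. For example, if $q$ is odd and $(a,q)=1$, then $\beta_q(a)=\prod_{p\mid q,\,p\equiv3\,(4)}(1+1/p)$.

One expects $N(x;q,\mathbf a)/N(x)$ to tend to $\prod_i\delta_q(a_i)$. David, Devin, Nam and Schlitt \cite{DDNS} gave a heuristic with secondary terms, based on the $k$-tuples conjecture of Freiberg, Kurlberg and Rosenzweig \cite{FKR}. Hypotheses of that kind also imply Poisson statistics \cite{FKR,He}, and the state of the conjecture is surveyed in \cite{Fr}. Unconditionally, Kimmel and Kuperberg \cite{KK1} found every admissible pattern of length three infinitely often. In \cite{KK2} they proved $N(x;q,\mathbf a)\gg N(x)$ when $q$ is odd and squarefree and $\mathbf a$ consists of two constant runs of reduced classes.

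We obtain the expected asymptotic, together with the exact range of moduli in which it holds in total variation.

\begin{theorem}\label{main}
Fix $M\ge2$ and let $q=q(x)$ be a positive integer. Then
\[
\sum_{\mathbf a\in(\Z/q\Z)^M}\Big|N(x;q,\mathbf a)-N(x)\prod_{i=1}^M\delta_q(a_i)\Big|=o(N(x))
\]
holds if and only if $q=o(\sqrt{\log x})$. In particular, for every fixed $q$ and every pattern of admissible classes,
\[
N(x;q,\mathbf a)\sim\delta_q(a_1)\cdots\delta_q(a_M)N(x).
\]
\end{theorem}

Call $q=q(x)$ \emph{rich} if each fixed positive integer divides $q$ for large $x$. Any $q=o(L)$ has a rich multiple that is $o(L)$, namely $q\cdot W!$ with $W\to\infty$ slowly. Theorem \ref{main} is deduced from the following result.

\begin{theorem}\label{tuples}
Fix $k\ge1$ and $H>0$, and let $q=o(L)$ be rich. Then
\[
\sum_{a\bmod q}\ \sum_{\substack{1\le h_1,\dots,h_k\le HL\\ \mathrm{distinct}}}
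\Bigg|\sum_{\substack{x<n\le2x\\ n\equiv a\bmod q}}\prod_{i=1}^k1_{\E}(n+h_i)-\frac xq\prod_{i=1}^k\frac{\beta_q(a+h_i)}L\Bigg|=o(x).
\]
\end{theorem}

The main terms add up to $(H^k+o(1))x$, and summing them over $a$ produces a truncated singular series. Thus the $k$-tuples asymptotic holds for almost all shifts at the scale of the average gap. This is an analog of the averaged Chowla theorem \cite{MRT}, in intervals that typically contain only boundedly many elements of $\E$. It also gives a local limit theorem for the exact values of consecutive gaps; see \eqref{llt}.

\begin{remark}
We obtain no rate of convergence. We therefore do not reach the secondary terms of \cite{DDNS}, the $k$-tuples conjecture for prescribed shifts, or a prescribed pattern when $q$ grows quickly.
\end{remark}

The proof has three parts. First, we use an upper bound sieve and the invariance of $\E$ under multiplication by primes $p\equiv1\bmod4$ to show that the correlations of $\E$ behave like moments of a random intensity. The combination of dilations and entropy goes back to Tao \cite{Ta}, and conditioning on a small random sample is the pinning method of \cite{Mo,RT}. Dilations with unusually many prime factors are used to avoid logarithmic averaging in recent work on two-point correlations; see \cite[\S1.2.2]{Wa}, and also \cite{OA}. Our count of close divisors is in the spirit of \cite{MT}. Second, we show that the intensity is not random. We pass to longer intervals by comparing dilations, as in \cite{Hi,TT}, and then extend the work of Matom\"aki and Radziwi\l\l\ \cite{MR1,MR2} to arbitrary periodic twists. Third, a de Finetti argument upgrades these statements to total variation.

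Section \ref{sec2} states the technical results and deduces both theorems. Sections \ref{sec3} and \ref{sec4} prove the two main technical results, and Section \ref{sec5} proves two routine estimates.

\section{Statement of technical results and proof of the main theorem}\label{sec2}

\subsection{Conventions and notation}
It suffices to prove convergence along an arbitrary nonprincipal ultrafilter on an arbitrary sequence $x\to\infty$. We fix one, and take all limits in $x$ along it. A \emph{modulus} is a sequence $q=o(L)$. For periodic $\psi$, we write $\delta(\psi)$ for its mean under $\delta$, or for the limit of this mean.

A \emph{test function} of order $\ell$, length $H$ and period $q$ is a uniformly bounded sequence of real measurable functions $\Psi(y;n_1,\dots,n_\ell)$ on $\mathbb R\times\Z^\ell$, supported on $y<n_i\le y+HL$ and unchanged when the modulus $q$ is added to all variables. For fixed $r>0$, put
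\[
S_r(\Psi)=\lim\frac1{rx}\int_{rx}^{2rx}\sum_{\substack{n_i\in\E\\ \text{distinct}}}\Psi\,dy,\qquad
I_q(\Psi)=\lim\frac1q\int_0^q\sum_{n_i\in\Z}\Psi\prod_i\frac{\beta_q(n_i)}L\,dy.
\]
In a product $\Psi\otimes\Psi'$ the factors share $y$ and have separate integer variables. Let $\chi_H(y;n)$ be the indicator of $y<n\le y+HL$. Since test functions may vary with $x$, statements valid for all of them are automatically uniform.

\subsection{Statement of the technical results}
Let $\E_0$ be the set of positive integers composed of primes $p\equiv1\bmod4$. If $d\in\E_0$, then $dn\in\E$ if and only if $n\in\E$.

\begin{lemma}\label{mean}
The following hold uniformly for $|\psi|\le1$ of period $q\le\log X$.

(a) We have $\sum_{n\le X,\,n\in\E}\psi(n)=(\delta(\psi)+o(1))N(X)$.

(b) There is a function $\varrho$ of total variation $O((\log X)^{-9/10})$ on $[X/2,4X]$ such that, for $y$ in this interval,
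\[
\sum_{X/2<n\le y,\ n\in\E_0}\psi(n)=\int_{X/2}^y\varrho(u)\,du+O(X/\log^{100}X).
\]
\end{lemma}

\begin{lemma}\label{sieve}
There is an absolute constant $C_0$ such that $S_r(\Psi)\le(C_0\ell)^\ell I_q(\Psi)$ for every test function $\Psi\ge0$ of order $\ell$ and rich period $q$. The same holds with $y$ averaged over $[r_1x,r_2x]$, for fixed $0<r_1<r_2$.
\end{lemma}

The heart of the paper is the following covariance inequality.

\begin{theorem}\label{cov}
Let $\psi$ be a fixed real periodic function, let $\phi=\chi_H\psi$, and let $\Psi$ be a test function of order $j\ge1$ and length $H$. For some $C>0$,
\[
|S_r(\Psi\otimes\phi)-S_r(\Psi)S_r(\phi)|^2\le C\big(S_r(\phi\otimes\phi)-S_r(\phi)^2\big).
\]
In particular, the right-hand side is nonnegative.
\end{theorem}

The sum $S_r(\phi\otimes\phi)$ omits the diagonal, so even the nonnegativity needs proof. The next result is contained in \cite{MR2} when $\psi=1$.

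\begin{theorem}\label{twist}
For every $\ep>0$ there is $H_1$ such that, for all fixed $H\ge H_1$ and $r>0$, and all $|\psi|\le1$ of period $q\le L$,
\[
\lim\ \min_c\frac1{rx}\int_{rx}^{2rx}\Big|\frac1H\sum_{y<n\le y+HL,\ n\in\E}\psi(n)-c\Big|\,dy\le\ep.
\]
\end{theorem}

\subsection{Nonnegative covariances vanish}

\begin{lemma}\label{vanish}
Let $q$ be a modulus, and let $\mc V$ consist of the bounded sequences of real functions on $\Z$ that have some fixed multiple of $q$ as a period. Put
\[
B_{r,H}(\psi)=H^{-2}S_r(\chi_H\psi\otimes\chi_H\psi)-\delta(\psi)^2.
\]
If all the forms $B_{r,H}$ are nonnegative on $\mc V$, then they all vanish on $\mc V$.
\end{lemma}

\begin{proof}
Write $B_t=B_{tr,tH}$ and $F(t)=\sup_{|\psi|\le1}B_t(\psi)^{1/2}$. By Lemma \ref{sieve}, $F$ is bounded and uniformly continuous in $\log t$. By Lemma \ref{mean}(a), $B_t(\psi)$ is at most the limiting variance of the normalized sum in Theorem \ref{twist}, with parameters $tr,tH$. That sum has bounded fourth moment for $tH\ge1$, so $F(t)\to0$ as $t\to\infty$. It remains to show that $F$ is constant.

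Let $\EE_p$ be the average, with weights $1/p$, over primes $p\le Z$ with $p\equiv1\bmod4$. We claim that
\begin{equation}\label{selfavg}
F(t)=\lim_{Z\to\infty}\EE_pF(t/p).
\end{equation}
This suffices. By the prime number theorem and uniform continuity, the average equals
\[
\frac1{\log\log Z}\int_2^ZF(t/v)\frac{dv}{v\log v}+o(1),
\]
and replacing $t$ by $1$ changes the integral by $O_t(1)$.

The bilinear form associated with $B_t$ is $O(\delta(|\psi|)\delta(|\psi'|))$ by Lemma \ref{sieve}. Hence its trace, relative to the norm $\delta(\psi^2)^{1/2}$, is $O(1)$ on the span of any finite partition of $1$ into indicators in $\mc V$. These spans are directed and have dense union. So $B_t$ extends to a nonnegative trace class form on the completion of $\mc V$. For any vectors $g_p$, the sum $\sum_pB_t(g_p)$ is at most the trace on their span times the norm of their Gram matrix.

Let $1_p$ be the indicator of $p\Z$. Dilation by $p$ gives $B_{t/p}(\psi(p\,\cdot))=B_t(p1_p\psi)$, so
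\[
F(t/p)=\sup_{|\psi|\le1}B_t(p1_p\psi)^{1/2}.
\]
The $1_p$ are independent under $\delta$, with means $1/p$. Taking $g_p=p^{-1/2}(p1_p-1)\psi$ gives
\begin{equation}\label{TK}
\sum_{p\equiv1\,(4)}p^{-1}B_t((p1_p-1)\psi)\ll1\qquad(|\psi|\le1).
\end{equation}
Thus $\liminf\EE_pF(t/p)\ge F(t)$.

For the reverse inequality, choose a finite partition such that the trace on the orthogonal complement of its span is at most $\ep$. Given $|\psi_p|\le1$, let $\psi_p^*$ equal, on each part $U$, the mean of $\psi_p$ on $U\cap p\Z$ (or $0$ if this set is null). The vectors $\sqrt p\,1_p(\psi_p-\psi_p^*)$ lie in that complement, and their Gram matrix has norm at most $4(1+\sum_p1/p)$. Hence $\EE_pB_t(p1_p(\psi_p-\psi_p^*))\le4\ep+o(1)$. Applying \eqref{TK} to each part gives $\EE_pB_t((p1_p-1)\psi_p^*)=o(1)$. The triangle inequality now gives $\limsup\EE_pF(t/p)\le F(t)+2\sqrt\ep$, which proves \eqref{selfavg}.
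\end{proof}

\subsection{Proof of Theorem \ref{tuples}}
Let $n$ be a uniform integer in $(rx,2rx]$. For $a\bmod q$ and $1\le h_i\le HL$, define
\begin{align*}
\mu_k(a,\mathbf h)&=H^{-k}\PP(n\equiv a\bmod q,\text{ and the $n+h_i$ are distinct elements of }\E),\\
\nu_k(a,\mathbf h)&=q^{-1}\nu^a(h_1)\cdots\nu^a(h_k),
\end{align*}
where $\nu^a$ is the probability measure proportional to $\beta_q(a+h)$. We must show that $\|\mu_k-\nu_k\|_1\to0$ when $r=1$.

\emph{Step 1: consistency.} By Theorem \ref{cov}, Lemma \ref{vanish} applies with modulus $1$. Thus $S_r(\chi_H\otimes\chi_H)=H^2$, and Theorem \ref{cov} gives $S_r(\Psi\otimes\chi_H)=HS_r(\Psi)$ for every $\Psi$. Taking $\Psi$ to be a suitable sign, we see that summing $\mu_{k+1}$ over $h_{k+1}$ gives $\mu_k$, up to $o(1)$ in $\ell^1$. For $k=0$ this is immediate from $q=o(L)$.

\emph{Step 2: a mixture of product measures.} Fix $k\ge2$, $\ep>0$ and a large integer $m$. Let $\mu$ be $\min(\mu_m,(C_0m)^m\nu_m)$, normalized to be a probability measure. It is symmetric in the $h_i$, and $\|\mu-\mu_m\|_1\to0$ by Lemma \ref{sieve} and Step 1.

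Let $\Lambda_i$ be the conditional law under $\mu$ of $h_{i+1}$ given $a,h_1,\dots,h_i$. Let $d_i$ be its expected relative entropy with respect to $\nu^a$. By symmetry $d_i$ increases with $i$, and the chain rule gives $\sum_{i<m}d_i\ll m\log m$. Hence some $i\le m/2-k$ has $d_i\ll\log m$ and $d_{i+k}-d_i\ll k(\log m)/m$. The conditional law of the next $k$ variables has expected relative entropy at most $k(d_{i+k}-d_i)$ with respect to $\Lambda_i^{\otimes k}$. Write $\Lambda=\Lambda_i$. For large $m$, Pinsker's inequality and Step 1 give
\begin{equation}\label{mixture}
\big\|\mu_l-q^{-1}\EE[\Lambda^{\otimes l}\mid a]\big\|_1\le\ep+o(1)\qquad(l\le k).
\end{equation}

\emph{Step 3: pairs.} Since $r,H,q,\ep$ were arbitrary, \eqref{mixture} shows that the form $S_r(\phi\otimes\phi)-S_r(\phi)^2$ is nonnegative on the span of the functions $\psi(n)1_I((n-y)/L)$. Here $I\subset(0,\infty)$ is a bounded interval, and the period of $\psi$ is any given modulus $q'$. By Lemma \ref{vanish} and translation of $y$, the form vanishes on each of these functions, and hence on their span. Approximation by step functions, using Lemma \ref{sieve}, gives
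\begin{equation}\label{pairs}
\frac Lx\sum_{\substack{n\ne n'\in\E\\ x<n\le2x}}\overline{\psi'(n)}\psi'(n')W\Big(\frac{n'-n}L\Big)\longrightarrow|\delta(\psi')|^2\int W
\end{equation}
for bounded complex $\psi'$ of period $o(L)$ and compactly supported Riemann integrable $W$.

Now take $r=1$. We claim that for every bounded $\phi(a,h)$,
\begin{equation}\label{cut}
(\mu_2-\nu_2)(\phi\otimes\phi)\to0.
\end{equation}
For $0<|n-n'|\le HL$, let $\kappa(n,n')$ be $qL^2/x$ times the number of $l$ with $lq+n,lq+n'\in\E$ and $x<lq+\min(n,n')\le2x$. For such pairs in the support of $\beta_q$, put
\[
\Delta(n,n')=\min\Big(\frac{\kappa(n,n')}{\beta_q(n)\beta_q(n')},4C_0^2\Big)-1,
\]
and otherwise put $\Delta=0$. By Lemma \ref{sieve}, the truncation changes our normalized sums by $o(1)$. So it suffices to show that the self-adjoint operator
\[
\mc Tf(n)=L^{-1}\sum_{n'}\Delta(n,n')\beta_q(n')f(n')
\]
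on $\ell^2(\Z,\beta_q)$ has norm $o(1)$.

Suppose not. As $\mc T$ commutes with translation by $q$, Fourier analysis gives a function $f(n)=\psi(n)e^{2\pi i\alpha n}$, with $\psi$ of period $q$ and $\delta(|\psi|^2)=1$, such that $\mc Tf=\pm\|\mc T\|f$. This equation shows that $\psi$ is bounded, and that
\begin{equation}\label{bloch}
\pm\|\mc T\|=\frac1{qL}\sum_{n\bmod q}\sum_{n'}\Delta(n,n')\beta_q(n)\beta_q(n')\overline{f(n)}f(n').
\end{equation}
For each fixed $\theta>0$, Dirichlet's theorem gives $s\le\theta L/q$ and $b$ with $|\alpha-b/(sq)|\le1/(\theta sL)$. Either $s$ is bounded for some $\theta$, or we can let $\theta\to0$ slowly while keeping $\theta s\ge1$. In both cases $\alpha=b/q'+O(1/L)$, where $q'=sq=o(L)$.

Put $\psi'(n)=\psi(n)e^{2\pi ibn/q'}$, and let $c$ be the mean of $\beta_q\psi'$ over a period. By \eqref{pairs}, the right side of \eqref{bloch} is $O(\big||\delta(\psi')|^2-|c|^2\big|)+o(1)$. If $s\mid b$, then $\delta(\psi')=c$. Otherwise $c=0$, and the character $e^{2\pi ibn/q'}$ is nontrivial on $q\Z_p$ for some $p$. Averaging the $p$-th factor of $\delta$ over the cosets of $q\Z_p$ makes $\delta(\psi')$ vanish. If $p^\nu\|q$, this changes $\delta$ by $O(p^{-\max(\nu,1)})$ in total variation, which is $o(1)$ since $q$ is rich. Thus $\|\mc T\|\to0$ after all, proving \eqref{cut}.

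\emph{Step 4: conclusion.} Apply \eqref{cut} to $\phi-\nu^a(\phi)$. By \eqref{mixture}, $\EE|\Lambda(\phi)-\nu^a(\phi)|^2\ll\ep+o(1)$. Using \eqref{mixture} again and letting $\ep\to0$, we obtain
\begin{equation}\label{products}
(\mu_k-\nu_k)(\phi_1\otimes\cdots\otimes\phi_k)\to0
\end{equation}
uniformly for bounded $\phi_i(a,h)$.

Fix $\ep$ once more. Since $d_i\ll\log m$, truncating the density $d\Lambda/d\nu^a$ at a large constant $B$ removes expected mass at most $\ep$. Call the truncated density $\lambda$, and put $f(a,\mathbf h)=\EE[\prod_l\lambda(h_l)\mid a]$. Then $\|\mu_k-f\nu_k\|_1\ll_k\ep$. Choose a polynomial $P$ with $|P(u)|\le1$ and $(u-1)P(u)\ge|u-1|-\ep$ on $[0,B^k]$. Each power of $f$ is an average of bounded product functions, so \eqref{products} gives $(\mu_k-\nu_k)(P(f))\to0$. Therefore
\[
\nu_k(|f-1|)\le\nu_k((f-1)P(f))+\ep\ll_k\ep.
\]
It follows that $\|\mu_k-\nu_k\|_1\ll_k\ep$. \qed

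\subsection{Proof of Theorem \ref{main}}
Suppose that $q=o(L)$. Replacing $q$ by a multiple can only increase the sum to be estimated, so assume that $q$ is rich. Theorem \ref{tuples} gives $S_1(\Psi)=I_q(\Psi)$ for all test functions of period $q$.

Let $\Psi$ be supported on $n_1<\cdots<n_M$, and put $u=(n_M-n_1)/L$. Weighting each tuple by the number of ways to choose $l$ further elements of $\E$ between $n_1$ and $n_M$ gives the limit $I_q(\Psi u^l/l!)$. By the Bonferroni inequalities, the consecutive tuples contribute $I_q(\Psi e^{-u})$.

Take $\Psi$ to be $1_{y<n_1\le y+L}1_{u\le H}$ times any bounded function of $n_1\bmod q$ and of the gaps. Then let $H\to\infty$ and sum over dyadic ranges. We find that, for a uniformly chosen $E_n\le x$, the joint law of $a=E_n\bmod q$ and the next $M-1$ gaps $g_i$ is within $o(1)$ in total variation of
\begin{equation}\label{llt}
\frac{\beta_q(a)}q\prod_{i=1}^{M-1}\beta_q(a+g_1+\cdots+g_i)\frac{e^{-g_i/L}}L.
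\end{equation}
No mass escapes as $H\to\infty$, because \eqref{llt} has total mass $1+o(1)$. The sum of $e^{-g/L}/L$ over positive $g$ in any class modulo $q$ is $(1+o(1))/q$. This proves sufficiency.

Conversely, suppose that $q/L\to\theta\in(0,\infty]$ along a sequence. By \eqref{llt}, applied with a small rich modulus, $g_1/L$ is asymptotically exponential. So the least residue of $g_1$ modulo $q$ lies in $(0,q/2)$ with probability tending to $(1+e^{-\theta/2})^{-1}>1/2$. Under the product law, $a_2-a_1$ is symmetric, so the corresponding probability is at most $1/2$. \qed

\section{Proof of the covariance inequality}\label{sec3}

We embed many dilates of a short interval in one long interval, and reveal a small random sample of the points of $\E$ there. The conditional intensity will be the random variable behind Theorem \ref{cov}. The main difficulty, handled in Lemma \ref{unpred}, is to show that this intensity has almost no large atoms.

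\subsection{Notation and setup}
Assume $|\psi|,|\Psi|\le1$. Let $Q$ be a period of $\psi$ divisible by $4$, and put $\kappa=1/\varphi(Q)$ and $C_1=e^{20/\kappa}$. Let $K$ be a large integer depending on $Q$, and put $K'=K+6$. We choose a small $\ep$, then a large integer $A$, and then let $z\to\infty$. The limit in $x$ is always taken first, and $o(1)$ refers to the double limit. Implied constants may depend on $Q,H,j$, but on $\ep,A$ only where indicated. Put
\[
\lambda=\log z,\qquad R=\lceil\lambda^{8j}\rceil,\qquad w=\exp(R^{10}),\qquad D=w^{K+1}.
\]
Let $\mc P_0,\mc P_1,\mc P_2$ be the primes $p\equiv1\bmod Q$ in $(z,z^2]$, $(z^2,w]$ and $(w,w^{K+2}]$ respectively. Let $\omega_i(n)$ count the primes of $\mc P_i$ dividing $n$, and put $\mc L=\sum_{p\in\mc P_1}1/p\asymp\log\log w$.

\emph{Small dilations.} Cut $(z,z^2]$ into $R^2$ intervals of equal logarithmic length. Each contains more than $\sqrt z$ primes of $\mc P_0$. Let $\mc B^*$ consist of the products of exactly $R-1$ distinct such primes from each interval. For uniform $b\in\mc B^*$, the variance of $\log b$ is at most $\lambda^2/R$. Hence, for some $D_0\le w$, the set $\mc B_0=\{b\in\mc B^*:|\log(b/D_0)|\le\ep/2\}$ has relative size $1-o(1)$.

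A \emph{cell} is a number $c=bp$ with $b\in\mc B_0$, $p\in\mc P_0$ and $p\nmid b$. Let $\mc C$ be the set of cells, and $\mc B$ the set of elements of $\mc B^*$ that divide a cell. Then $b=(1+O(\ep))D_0$ on $\mc B$, and
\begin{equation}\label{design}
\text{each cell has exactly $R$ divisors in $\mc B$, and two cells share at most one.}
\end{equation}
Put $\mc N=|\mc B|/R$. The average of $\sum_{c:\,b\mid c}$ over $b\in\mc B$ is $\mc N^{-1}\sum_c$.

\emph{Large dilations.} A \emph{signature} is a squarefree product of primes in $\mc P_1\cup\mc P_2$. Write $d^\flat$ for the $\mc P_1$-part of a signature $d$. Let $\mc D$ consist of the signatures with
\[
D<d\le(1+\ep)D,\quad\omega_2(d)=1,\quad d^\flat\le w^K,\quad|\omega_1(d)-C_1\mc L|\le\mc L^{2/3},
\]
and let $\pi$ be the probability measure on $\mc D$ proportional to $C_1^{\omega_1(d)}$. Let $\mc S$ consist of the signatures $s$ with $\omega_2(s)=A$, $|\omega_1(s)-\mc L|\le\mc L^{2/3}$, and
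\begin{equation}\label{regular}
\#\{p\mid s:w^t<p\le w\}\ge\tfrac\kappa2\log(1/t)-K
\end{equation}
for all dyadic $t$ with $w^t\ge z^2$. Here \emph{dyadic} means one of $1,\frac12,\frac14,\dots$. Let $\Sigma$ consist of the signatures with $|\omega_1(\sigma)-(C_1+1)\mc L|\le2\mc L^{2/3}$. The \emph{mass} of $\sigma$ is
\[
m(\sigma)=\pi\{d:d\mid\sigma,\ \sigma/d\in\mc S\}.
\]
When it is positive, let $\pi_\sigma$ be $\pi$ conditioned on this set.

Let $c(n)$ and $\sigma(n)$ be the products of the primes dividing $n$ in $\mc P_0$ and in $\mc P_1\cup\mc P_2$. Let $\eta_0$ be the density of the $n$ with $\omega_0(n)=1$, and $\eta$ the density of those that also have $\sigma(n)\in\mc S$. Then $\eta_0\gg1$ and $\eta\gg_A1$. Indeed, the left side $k$ of \eqref{regular} has $\EE2^{-k}\ll t^{\kappa/2}$. So \eqref{regular} fails at $t$ with probability $O(2^{-K}t^{\kappa(1-\log2)/2})$, which is summable. The condition on $\omega_1$ is handled by Chebyshev's inequality.

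\emph{The long interval.} Independently choose $b$ uniformly in $\mc B$, $d$ with law $\pi$, and $Y$ uniformly in $[rD_0Dx,2rD_0Dx]$. Call $(\sigma(v),c(v))$ the \emph{mark} of $v$, and put
\[
\mc X=\{v\in\E\cap(Y,Y+2D_0DHL]:(\sigma(v),c(v))\in\Sigma\times\mc C\}.
\]
For $U\subset\Sigma\times\mc C$, let $\rho(U)$ be $2D_0DH$ times the density of the integers with mark in $U$. For nonnegative functions $f_i$ of the mark, Lemma \ref{sieve} gives, in the limit in $x$,
\begin{equation}\label{moments}
\EE\sum_{v_i\in\mc X\text{ distinct}}\ \prod_{i=1}^\ell f_i(v_i)\le(C_0\ell)^\ell\prod_{i=1}^\ell\int f_i\,d\rho.
\end{equation}
In particular,
\begin{equation}\label{tail}
\PP(\text{at least $\ell$ points of $\mc X$ have marks in }U)\le(eC_0\rho(U))^\ell.
\end{equation}
Put $\mc M=\rho(\Sigma\times\mc C)\le w^{K+3}$. The integers not coprime to $bd$ have density $o(1)$, so $\int m\,d\rho\asymp\eta\mc N$. In particular $\mc M\gg\eta\mc N$.

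\subsection{Auxiliary lemmas for signatures}
Let $\tau_*$ be the largest dyadic number not exceeding $(\log w)^{-1/2}$. Fix a dyadic $\tau_0\le1/(2K')$ with $7\tau_0^2<\ep$, and put $\zeta=\tau_0^8/(K'+1)^2$. Let $\alpha_\sigma(\tau)$ be the probability that two independent samples from $\pi_\sigma$ have the same prime factors above $w^\tau$. Call $\sigma$ \emph{good} if $0<m(\sigma)\le\lambda^{1/8}\mc N/\mc M$ and $\alpha_\sigma(\tau)\le\zeta\tau^8$ for all dyadic $\tau\ge\tau_*$.

\begin{lemma}\label{good}
If $A$ is large in terms of $\ep$, the signatures that are not good contribute a proportion at most $3\ep$ of $\int m\,d\rho$.
\end{lemma}

\begin{proof}
On pairs of coprime signatures with $\omega_2(d)=1$ and $\omega_2(s)=A$, consider the law $\PP_0$ proportional to $C_1^{\omega_1(d)}/\varphi(ds)$. Independently for each $p\in\mc P_1$, we have $p\mid d$ with probability $C_1/(p+C_1)$ and $p\mid s$ with probability $1/(p+C_1)$. The primes from $\mc P_2$ are independent with law proportional to $1/(p-1)$, conditioned on being distinct, an event of probability $1-o(1)$.

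Let $G$ be the event $\{d\in\mc D,s\in\mc S\}$. Its conditions on $\mc P_1$ hold with probability at least $1/2$, by the estimates above and Markov's inequality for $\log d^\flat$. The prime number theorem, applied to $d/d^\flat$, then gives $g:=\PP_0(G)\gg\ep/\log w$. Conditional on $G$, the law of $\sigma=ds$ is proportional to $m\,d\rho$, and the law of $d$ given $\sigma$ is $\pi_\sigma$.

Under $\PP_0$, resample $(d',s')$ independently given $\sigma$, and define $G'$ accordingly. We claim that
\begin{equation}\label{close}
\PP_0(G,\ G',\ \text{and $d,d'$ agree above }w^\tau)\ll\frac{\tau^9}{A\log^2w}\qquad(\tau\ge\tau_*).
\end{equation}
Given all choices in $\mc P_1$, the probability that $d$ and $d'$ use the same prime of $\mc P_2$, and that $d$ has the required size, is $O(1/(A\log w))$. We also need $|\log(d^\flat/d'^\flat)|\le1$.

Suppose that the largest prime of disagreement lies in $(w^{t/2},w^t]$, with $t\le\tau$ dyadic. The probability that \eqref{regular} holds at $t$ and that there is agreement in $(w^t,w]$ is at most $(C_1+1)^{K-\frac\kappa2\log(1/t)}\ll t^{10}$. This event is independent of the contribution $V$ of the primes up to $w^t$ to $\log(d/d')$. Each such prime independently contributes each of $\pm\log p$ with probability at most $1/p$, and otherwise contributes $0$. So the probability that $|V|\le1$, with some disagreement in $(w^{t/2},w^t]$, is at most
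\[
2\,\EE\sum_\pm\sum_{w^{t/2}<p\le w^t}\frac{1_{|V\pm\log p|\le1}}p\ll\frac1{t\log w}.
\]
Summing over $t$ gives $O(\tau^9/\log w)$. If there is no disagreement, the smallest $t$ in \eqref{regular} gives the bound $O(\log^{-9}w)$, which is smaller. This proves \eqref{close}.

Put $u(\sigma)=\PP_0(G\mid\sigma)$. Conditional on $G$, we have $u<\ep g$ with probability at most $\ep$. Also, $\EE_0[\alpha_\sigma(\tau)1_{u\ge\ep g}\mid G]$ is at most the left side of \eqref{close} divided by $\ep g^2$, so it is $O_\ep(\tau^9/A)$. By Markov's inequality, for large $A$ the conditions on $\alpha_\sigma$ fail with conditional probability at most $2\ep$.

When $d,d'$ use different primes of $\mc P_2$, both have the required size with probability $O(\log^{-2}w)$. Together with \eqref{close}, this gives $\EE_0[u\mid G]\ll_\ep g$. Thus $u\le\mc Lg$ with conditional probability $1-o(1)$. The signatures with $\omega_2=A+1$ carry a proportion $\gg_A1$ of $\rho$. Among these, $\PP_0(\sigma)\varphi(\sigma)$ varies by a factor at most $(C_1+1)^{4\mc L^{2/3}}=\lambda^{o(1)}$. Since $\PP_0(\sigma\mid G)=\PP_0(\sigma)u(\sigma)/g$, the inequality $u\le\mc Lg$ implies $m(\sigma)\mc M\le\lambda^{o(1)}\int m\,d\rho$. This gives the remaining condition.
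\end{proof}

Define the \emph{overlap} of a point $v$ with a mark $(\sigma,c)$ to be
\[
f_{\sigma,c}(v)=1_{c(v)=c}\,\pi_\sigma\{d:d\mid v\}.
\]

\begin{lemma}\label{overlap}
Fix a dyadic $\tau_1\le\tau_0$. Uniformly for good $\sigma$ and $c\in\mc C$, each of the following holds for $f=f_{\sigma,c}$ with probability $1-O_{\ep,A}(w^{-K'})$.

(a) Fewer than $\tau_1^{-2}$ points of $\mc X$ have $f(v)\ge\tau_1^4$, and the sum of $f$ over the other points is at most $7\tau_1^2$.

(b) We have $\sum_{v\in\mc X}f(v)<\ep$.
\end{lemma}

\begin{proof}
Let $\tau\ge\tau_*$ be dyadic. If $f(v)\ge\tau^4$, then with probability at least $\tau^8/2$ two samples $d,d'$ from $\pi_\sigma$ both divide $v$ and disagree above $w^\tau$. For such a pair $[d,d']\ge Dw^\tau$. Hence $\rho\{f\ge\tau^4\}\ll\tau^{-8}w^{-\tau}$. By \eqref{tail}, the probability that at least $\tau^{-2}$ points have $f\ge\tau^4$ is at most $w^{-1/(2\tau)}$. Exclude these events for $\tau_*\le\tau\le\tau_1$. The points with $\tau_*^4\le f<\tau_1^4$ then contribute at most $\sum_{\tau\le\tau_1/2}16\tau^2\le6\tau_1^2$.

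Next, $\int f\,d\rho\ll1/z$. Put $\ell=\lceil\log w\rceil$. If the points with $f<\tau_*^4$ contribute more than $\tau_1^2$, then the sum in \eqref{moments}, with all $f_i=f$, is at least $(\tau_1^2-\ell\tau_*^4)^\ell$. This has probability at most $O(\ell/(z\tau_1^2))^\ell\le w^{-K'}$, proving (a).

For (b), use (a) with $\tau_1=\tau_0$. It remains to exclude points with $f\ge\tau_0^4$. Each prime of $\mc P_2$ divides $d$ with $\pi_\sigma$-probability at most $\sqrt\zeta$. So such a point is divisible by at least $K'+1$ of the $A+1$ primes of $\mc P_2$ in $\sigma$. For each $d$, the marks with cell $c$ and signature divisible by $d$ and by $K'$ other such primes have measure $O(2^Aw^{-K'})$. Averaging over $d$ gives $\rho\{f\ge\tau_0^4\}\ll\tau_0^{-4}2^Aw^{-K'}$, and \eqref{tail} applies.
\end{proof}

\subsection{Revealing a random set of cells}
Say that $v\in\mc X$ \emph{occupies} $(d,c)$ if $c(v)=c$, $d\mid\sigma(v)$ and $\sigma(v)/d\in\mc S$. Let $\mc Z$ be the set of occupied pairs. For $a\bmod Q$, let $\xi_a(d,c)$ be the indicator that $(d,c)$ is occupied by some $v\equiv a\bmod Q$ with $v\le Y+D_0DHL$.

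Let $q'$ be a rich multiple of the period of $\Psi$ times all the primes of $\mc P_0\cup\mc P_1\cup\mc P_2$. Let $\mc R_1,\mc R_2,\dots$ be independent random sets, each containing each cell independently with probability $\lambda^{-3}$. Let $\mc F_i$ be generated by $Y\bmod q'$, the sets $\mc R_1,\dots,\mc R_i$, and the positions $v-Y$ of the points of $\mc X$ whose cells lie in these sets. We call these points \emph{revealed}. Put $g_{a,i}=\EE[\xi_a\mid\mc F_i]$.

Let $h$ be the binary entropy function. The quantity $\EE\sum_a\sum_{c:\,b\mid c}h(g_{a,i}(d,c))$ decreases with $i$. It is $O(\lambda)$, since $\PP(\xi_a(d,bp)=1)\ll1/p$. So for some $i\le\lambda^2$ it drops by $O(1/\lambda)$ at the next step. The drop is an expected sum of relative entropies of Bernoulli laws, and the relative entropy for parameters $s,t$ is at least $(s-t)^2/(2s+2t)$. By Cauchy--Schwarz,
\begin{equation}\label{stable}
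\EE\sum_a\sum_{c:\,b\mid c}|g_{a,i+1}(d,c)-g_{a,i}(d,c)|\ll\lambda^{-1/2}.
\end{equation}
Fix this $i$, and write $\mc F=\mc F_i$ and $g_a=g_{a,i}$.

\begin{lemma}\label{replace}
Let $\Phi(d,b)$ be a sum of terms indexed by tuples of at most $j$ distinct cells divisible by $b$. Suppose that each term is determined by $d,b,\mc F$ and the positions of the points in its cells. Suppose also that the sum $\Phi^*$ of their absolute values has fourth moment $O_{\ep,A}(1)$. Let $\Phi_c$ omit the terms involving $c$. Then, for any $\mc F$-measurable $|\theta(d,c)|\le1$,
\[
\EE\sum_{c:\,b\mid c}\theta(d,c)\,(\xi_a-g_a)(d,c)\,\Phi_c(d,b)=o(1).
\]
\end{lemma}

\begin{proof}
The left side is $\mc N^{-1}\EE\sum_c\theta(\xi_a-g_a)T_c$, where $T_c=R^{-1}\sum_{b\mid c}\Phi_c(d,b)$. Form $\widehat T_c$ by keeping only the terms whose cells all lie in $\mc R_{i+1}$, each divided by the probability of being kept. Given all the other randomness, $\widehat T_c$ has mean $T_c$, and its $R$ summands are independent by \eqref{design}. So the conditional mean of $|\widehat T_c-T_c|$ is at most
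\[
\lambda^{3j}R^{-1/2}\cdot\frac1R\sum_{b\mid c}\big(1+\Phi^*(d,b)^2\big).
\]
The sum $\sum_{c:\,b\mid c}(\xi_a+g_a)$ has bounded second moment, by \eqref{moments} and Jensen's inequality. We may therefore truncate $T_c$ to $[-\lambda^{1/4},\lambda^{1/4}]$, and then replace it by the truncation of $\widehat T_c$, at a total cost of $O_{\ep,A}(\lambda^{-1/4})$. The latter is $\mc F_{i+1}$-measurable, so we may now replace $\xi_a$ by $g_{a,i+1}$. By \eqref{stable}, what remains is $O(\lambda^{-1/4})$.
\end{proof}

\subsection{Few occupied pairs are predictable}
Fix $\gamma>0$, independent of $z$, with $\gamma\le\ep\eta$ for all large $z$. Put
\[
\mc U=\{(d,c):\PP((d,c)\in\mc Z\mid\mc F)\ge\gamma\}.
\]

\begin{lemma}\label{unpred}
We have $\EE\sum_{(d,c)\in\mc Z\cap\mc U}\pi(d)\ll\ep\eta\mc N$.
\end{lemma}

\begin{proof}
Take $J=\lceil1/\gamma\rceil$ copies of $\mc X$, conditionally independent of each other and of $\mc X$ given $\mc F$. Only their marks matter, and we generate these from the data of $\mc F$ and independent auxiliary randomness. Let $\mc X'$ be the collection of their points of positive mass, and $\mc Z'$ the set of pairs that these occupy. Each pair in $\mc U$ lies in $\mc Z'$ with conditional probability at least $1/2$. So it suffices to show that
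\[
\EE\sum_{v\in\mc X}m(\sigma(v))\,\pi_{\sigma(v)}\{d:(d,c(v))\in\mc Z'\}\ll\ep\eta\mc N.
\]
Call $v$ \emph{exposed} if $\sigma(v)$ is good and the last factor is at least $2\ep$. The other points contribute acceptably, by Lemma \ref{good}. Put
\[
n_1=\lceil\mc M\lambda^{-1/2}\rceil,\qquad n_2=\lceil\mc M\lambda^{-1/4}\rceil.
\]
We shall show that with probability $1-o(1)$ at most $n_1+n_2$ points are exposed. Their mass is then $o(\mc N)$, by the definition of good. This is enough, because the total mass of $\mc X$ has second moment $O(\mc N^2)$.

\emph{A small set containing the exposed marks.} Choose a dyadic $\tau_1\le\tau_0$ with $7J\tau_1^2\le\ep$. Let $\mc K_1$ consist of the good marks for which Lemma \ref{overlap}(a) fails in one of the copies. Let $\Omega$ be the set of pairs
\[
\big(\gcd(\sigma(v),\sigma(v')),\,c(v)\big),
\]
where $v\in\mc X$ has a good mark outside $\mc K_1$, and $v'\in\mc X'$ has overlap at least $\tau_1^4$ with that mark. Then $|\Omega|\le J\tau_1^{-2}|\mc X|$. Let $\mc K_2$ consist of the good marks $(\sigma,c)$ with
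\[
\pi_\sigma\{d:d\mid t\text{ for some }(t,c)\in\Omega\}\ge\ep.
\]
Every exposed point has its mark in $\mc K=\mc K_1\cup\mc K_2$. Indeed, outside $\mc K_1$ the points of $\mc X'$ with overlap below $\tau_1^4$ cover $\pi_\sigma$-measure at most $\ep$, so the others cover at least $\ep$.

If $(t,c)\in\Omega$, then $t$ divides a point of $\mc X$ in the cell $c$. Hence Lemma \ref{overlap}(b) fails, for $\mc X$ itself, at every mark of $\mc K_2$. The two parts of that lemma give $\EE\rho(\mc K)\ll_{\ep,A}\mc Mw^{-K'}\le w^{-3}$. By Markov's inequality, with probability $1-o(1)$,
\begin{equation}\label{typical}
\rho(\mc K)\le w^{-2},\qquad|\mc X|,|\mc X'|\le\lambda\mc M,\qquad\text{at most $n_1$ points are revealed.}
\end{equation}

\emph{A union bound.} Fix the sets $\mc R_l$ and the auxiliary randomness. Then $Y\bmod q'$ and the revealed positions determine $\mc X'$ and $\mc K_1$. Each signature in $\mc X'$ has $(\log w)^{O(1)}$ divisors. Under \eqref{typical}, $\Omega$ is therefore a subset of size $O_{\ep,A}(\lambda\mc M)$ of a known set of size at most $\mc M(\log w)^{O(1)}$. This leaves at most
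\[
\exp\big(O_{\ep,A}(\lambda\mc M\log\log w)\big)\le w^{n_1}
\]
candidates for $\mc K$. We retain those of measure at most $w^{-2}$.

For each $l\le n_1$, count the choices of $l$ points of $\mc X$, of a candidate that would arise if these were the revealed points, and of $n_2$ further points with marks in that candidate. This count is given by a test function of order $l+n_2$ and period $q'$. Apply Lemma \ref{sieve}, summing first over the last $n_2$ points. The probability that \eqref{typical} holds and that $n_2$ unrevealed points have marks in $\mc K$ is at most
\[
\sum_{l\le n_1}\frac{(C_0(l+n_2))^{l+n_2}}{l!\,n_2!}\mc M^lw^{n_1-2n_2}
\le(n_1+1)(2eC_0)^{n_1+n_2}w^{(K+4)n_1-2n_2}.
\]
This is $o(1)$, since $n_1=o(n_2)$.
\end{proof}

\subsection{Proof of Theorem \ref{cov}}
Define
\[
\Xi=\frac1\eta\sum_{c:\,b\mid c}\sum_a\psi(a)\xi_a(d,c),\qquad
\Pi=\frac1{\eta_0^j}\sum\Psi\Big(\frac Y{bd};\frac{v_1}{bd},\dots,\frac{v_j}{bd}\Big),
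\]
where the $v_l\in\mc X$ are multiples of $bd$ in distinct cells. Let $\circ$ denote a product of such sums with the terms that repeat a cell omitted. We claim that, for large $z$,
\begin{equation}\label{four}
\big(\EE\Pi,\ \EE\Xi,\ \EE(\Xi\circ\Pi),\ \EE(\Xi\circ\Xi)\big)
=\big(S_r(\Psi),\ S_r(\phi),\ S_r(\Psi\otimes\phi),\ S_r(\phi\otimes\phi)\big)+O(\ep).
\end{equation}

Substitute $v=bdn$, noting that $bd\in\E_0$ and $bd\equiv1\bmod Q$. By Lemma \ref{sieve}, the following cases contribute $o(1)$: $b\notin\mc B_0$; $(n,bd)>1$; $\sigma(bdn)\notin\Sigma$; and two variables $n$ sharing a prime of $\mc P_0$. Since $bd=(1+O(\ep))D_0D$, adjusting the range of $Y/(bd)$ and the length of the interval costs $O(\ep)$.

We are left with the right side of \eqref{four} with an extra weight $\Theta_z(\mathbf n)$, a product of normalized indicators. This weight has mean $1$, is $O_A(1)$, and has a period composed of primes exceeding $z$. Hence $\Theta_z\to1$ weakly in $L^2$ of the relevant power of $\delta$. For a given test function $\Psi'$, the functional $\Theta\mapsto S_r(\Psi'\Theta)$ on fixed periodic functions is bounded in this $L^2$ norm, by Lemma \ref{sieve}. So the weight can be removed as $z\to\infty$, proving \eqref{four}.

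Next, delete from $\Xi$ the terms with $(d,c)\in\mc U$. By Lemma \ref{unpred} this changes $\EE\Xi$ by $O(\ep)$. By Cauchy--Schwarz and \eqref{moments}, it changes $\EE(\Xi\circ\Pi)$ by $O(\eta^{-1}\sqrt{\ep\eta}\sqrt\eta)=O(\sqrt\ep)$. For $\Xi\circ\Xi$, put
\[
T(d,c)=\frac1R\sum_{b\mid c}\#\{c'\ne c:b\mid c',\ (d,c')\in\mc Z\}.
\]
Different $b$ involve different cells $c'$, so \eqref{moments} gives $\mc N^{-1}\EE\sum_c1_{\mc Z}(d,c)T(d,c)^2\ll\eta^3+1/R$. The change in $\EE(\Xi\circ\Xi)$ is therefore $O(\eta^{-2}\sqrt{\ep\eta}\sqrt{\eta^3})=O(\sqrt\ep)$.

Now use Lemma \ref{replace}, one factor at a time, to replace the trimmed sum by
\[
\Lambda=\frac1\eta\sum_{\substack{c:\,b\mid c\\ (d,c)\notin\mc U}}\sum_a\psi(a)g_a(d,c).
\]
Each cell contributes $O(\gamma/\eta)=O(\ep)$ to $\Lambda$, so restoring the terms with a repeated cell costs $O(\ep)$. Thus $\EE\Pi$, $\EE\Lambda$, $\EE\Lambda\Pi$ and $\EE\Lambda^2$ equal the four quantities on the right of \eqref{four}, up to $O(\sqrt\ep)$. Moreover $\EE\Pi^2\ll1$, uniformly in $\ep$ and $A$. The theorem follows from $\operatorname{Cov}(\Lambda,\Pi)^2\le\EE\Pi^2\cdot\operatorname{Var}\Lambda$ on letting $\ep\to0$. \qed

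\section{Short intervals with a periodic twist}\label{sec4}

We prove Theorem \ref{twist}. The scheme is that of \cite{MR1,MR2}: a large value of one prime polynomial is used as an amplifier for a longer one. Since $\psi(pm)$ does not factor, we use its singular value decomposition, and we let the rank determine the next range of primes.

\subsection{Reduction to a mean square}
Each $n\in\E$ is uniquely $un_0$, with $n_0\in\E_0$ and with $u=2^iv^2$ free of primes $p\equiv1\bmod4$. We have $N(X/u)\ll u^{-3/4}N(X)$ and $\sum_uu^{-3/4}<\infty$. Discarding large $u$, it suffices to prove the theorem with $\E_0$ in place of $\E$.

Put $X=rx$. Fix a smooth $V$, supported in $[1/2,4]$ and equal to $1$ on $[1,3]$. With $\varrho$ from Lemma \ref{mean}(b), put $c=L\varrho(X)\ll1$ and
\[
F(t)=\frac LX\sum_{n\in\E_0}\psi(n)V(n/X)n^{-it},\qquad F_0(t)=\frac cX\int V(u/X)u^{-it}\,du.
\]
If $\sum_\omega a_\omega e^{it\omega}$ is nonnegative, its integral over $[-T,T]$ is $O(T\sum_{|\omega|\le1/T}|a_\omega|)$, by the Fej\'er kernel. Together with the upper bound sieve for $n$ and $n+h$, this gives
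\begin{equation}\label{mvt}
\int_{-T}^T|F|^2\ll1+TL/X.
\end{equation}

Let $i_0$ be large, put $H_0=\exp(2\exp(2^{i_0+1}))$, and from now on let $T=X/(H_0L)$. We shall prove that
\begin{equation}\label{goal}
\int_{\log^{20}X\le|t|\le T}|F|^2\ll2^{-i_0}+o(1).
\end{equation}
By Lemma \ref{mean}(b) and partial summation, $\int_{|t|\le\log^{20}X}|F-F_0|^2=o(1)$. Put $\theta=H_0^2L/X$. Plancherel's theorem, \eqref{mvt} and \eqref{goal} then give
\[
\int_X^{5X/2}\Big|H_0^{-2}\sum_{\substack{y<n\le ye^\theta\\ n\in\E_0}}\psi(n)-\frac{cy}X\Big|^2\frac{dy}y
\ll\int\frac{|F-F_0|^2}{1+\theta^2t^2}\,dt+o(1)\ll2^{-i_0}+o(1).
\]
Tiling $(y,y+HL]$ by such intervals leaves $O(H_0^2)$ points on average, so the theorem follows.

\subsection{Extracting a prime}
\emph{Range $i$} consists of the primes $p\equiv1\bmod4$ with $2^i<\log\log p\le2^{i+1}$. Range $*$ consists of those with $(\log X)^{0.7}<\log p\le(\log X)^{0.9}$. We only use primes of size $X^{o(1)}$. For a given range let $\mc L=\sum1/p$, and cut the range into bins $\mc J$ of logarithmic length between $1/\mc L$ and $2/\mc L$. A bin with left endpoint $P$ has $P/\log^2P\le|\mc J|\le P$. Put
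\[
G_{\mc J}(t)=\frac{LP}{X|\mc J|}\sum_{p\in\mc J}\sum_{m\in\E_0}\psi(pm)V(Pm/X)(pm)^{-it},\qquad
F_i=\sum_{\mc J}\frac{|\mc J|}{P\mc L}G_{\mc J}.
\]
The weights here have bounded sum. Apart from the factor $L/X$, the coefficients of $F-F_i$ are $O(|1-W(n)|+1/\mc L)$, where $\mc LW(n)$ counts the prime factors of $n$ in the range. The sequence $(1-W(n))^2$ has mean at most $1/\mc L$. It is equidistributed, with error $X^{o(1)}$, to moduli composed of primes $p\equiv3\bmod4$. Sieving this sequence in the proof of \eqref{mvt} gives
\begin{equation}\label{extract}
\int_{-T}^T|F-F_i|^2\ll1/\mc L.
\end{equation}

Let $\Gamma$ be the set of classes modulo $q$ coprime to the primes $p\mid q$ with $p\equiv3\bmod4$. With uniform probability measures on $\mc J$ and $\Gamma$, take a singular value decomposition
\[
\psi(pm)=\sum_ls_lv_l(p)\phi_l(m),\qquad s_1\ge s_2\ge\cdots,\qquad\sum_ls_l^2\le1.
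\]
Write $\widehat v(t)=|\mc J|^{-1}\sum_{p\in\mc J}v(p)p^{-it}$. For each power of two $k\le P$, put
\[
Z_{\mc J,k}=\sum_{k\le l<2k}|\widehat v_l|^2,\qquad
Y_{\mc J,k}(t)=\sum_{k\le l<2k}s_l^2\Big|\frac{LP}X\sum_{m\in\E_0}\phi_l(m)V(Pm/X)m^{-it}\Big|^2.
\]
Then $Z_{\mc J,k}\le1$ by Bessel's inequality, and
\begin{equation}\label{ZY}
|G_{\mc J}|^2\ll\log P\sum_kZ_{\mc J,k}Y_{\mc J,k}.
\end{equation}

\begin{lemma}\label{amp}
Let $\mc J,\mc J'$ be bins with left endpoints $P,P'$, let $v$ be a unit vector on $\mc J$, and let $\ell\ge0$ satisfy $P^\ell\le X^{o(1)}$. Then, with $0^0=1$,
\[
\int_{-T}^T|\widehat v|^{2\ell}Y_{\mc J',k'}\ll k'^{-1/2}+\frac{P'}{H_0}\Big(\frac{2\ell}{|\mc J|}\Big)^\ell.
\]
\end{lemma}

\begin{proof}
The kernel $\mc Y(m,m')=\sum_{k'\le l<2k'}s_l^2\phi_l(m)\overline{\phi_l(m')}$ of $\mc J'$ has $\|\mc Y\|_2\le k'^{-1/2}$. It also has $|\mc Y|\le1$, because $\sum_ls_l^2|\phi_l(m)|^2\le1$. Put $M=X/P'$. For coprime $a,a'\in\E_0$ of size $X^{o(1)}$, we claim that
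\begin{equation}\label{ratio}
\frac{TL^2}{M^2}\sum_{\substack{m,m'\in\E_0\cap[M/2,4M]\\ |\log(am/a'm')|\le1/T}}|\mc Y(m,m')|\ll k'^{-1/2}+\frac{P'}{H_0\max(a,a')}.
\end{equation}
We may assume $a\asymp a'$. Use unimodular coordinates $(h,n)$ for $(m,m')$, with $h=am-a'm'$. Then $|h|\le U$, where $U\asymp aH_0L/P'$. For given $h$, the variable $n$ lies in an interval of length $O(M/a)$. There are $O(M/(aL))$ terms with $h=0$, and they give the second term of \eqref{ratio}.

For $h\ne0$ put $\mathfrak s(h)=|h|/\varphi(|h|)$, and sieve $n$ in each class modulo $q$. These terms contribute
\[
\ll\frac1U\sum_{0<|h|\le U}\mathfrak s(h)\,\frac q{|\Gamma|^2}\sum_{\substack{n\bmod q\\ m,m'\in\Gamma}}|\mc Y(m,m')|.
\]
The inner sum has at most $\mathfrak s(h)|\Gamma|^2/q$ terms, and $\mathfrak s^3$ has bounded mean. So the expression is $O(1)$. This suffices if $U<q$, since then $P'/(aH_0)\gg1$. If $U\ge q$, each pair of classes $(m,m')$ occurs $O(U/q)$ times, and Cauchy--Schwarz gives $O(\|\mc Y\|_2)$. This proves \eqref{ratio}.

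Expand $|\widehat v|^{2\ell}$ over two $\ell$-tuples of primes, let $a/a'$ be the reduced ratio of their products, and apply the Fej\'er bound and \eqref{ratio}. The coefficients have absolute sum at most $1$. Given one tuple, each entry of the other that does not occur in it contributes a factor at least $P$ to the reduced ratio. So the mean of $1/\max(a,a')$ over the other tuple is at most $(\ell/|\mc J|+1/P)^\ell$. Schur's test completes the proof.
\end{proof}

\subsection{The iteration}
Put $e_i=10^{-3}(1-1/i)$. For a bin in range $i$, call $t$ \emph{exceptional for $(\mc J,k)$} if
\[
Z_{\mc J,k}(t)>\vartheta:=P^{-e_i}k^{1/3}.
\]
This requires $k\le P^{3e_i}$. Call such a pair \emph{terminal} if $P\ge\log^{10}X$. Otherwise put $\Delta=\max(k,\exp\sqrt{\log P})$, and define its \emph{target} $i'$ by $2\log\Delta\le2^{i'}<4\log\Delta$. Then $i'>i$, and the bins in range $i'$ satisfy
\[
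\Delta^2\le\log P'\le\Delta^8\le(\log X)^{1/4}.
\]
Given $|t|\le T$, start at range $i_0$. If $t$ is exceptional for no pair in the current range $i$, put it in $\mc T_i$. If it is exceptional for a terminal pair there, put it in $\mc T_*$. Otherwise move to the target of the first pair for which it is exceptional, and repeat.

We show that
\begin{equation}\label{Ti}
\int_{\mc T_i}|F_i|^2\ll2^{-i}.
\end{equation}
For $i=i_0$, use \eqref{ZY} and Lemma \ref{amp} with $\ell=0$, noting that $H_0\ge P^2$.

Now let $(\mc J,k)$ in range $i$ have target $i'$, and let $(\mc J',k')$ belong to range $i'$. Put
\[
Q=\frac{|\mc J|}{2\Delta^8}\ge\sqrt P,\qquad\ell=\Big\lceil\frac{\log(P'\sqrt{k'})}{\log Q}\Big\rceil.
\]
Then $k\le\ell\le\Delta^8$, and so $(2\ell/|\mc J|)^\ell\le1/(P'\sqrt{k'})$. The unit sphere in the span of the $v_l$ with $k\le l<2k$ has a $\frac12$-net of size at most $25^k$. Hence $Z_{\mc J,k}^\ell$ is at most $100^\ell$ times the average of $|\widehat v|^{2\ell}$ over the net. By Lemma \ref{amp}, the integral of $Y_{\mc J',k'}$ over the $t$ exceptional for $(\mc J,k)$ is $O((100/\vartheta)^\ell k'^{-1/2})$.

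Since $P\le Qk^8\exp(9\sqrt{\log P})$ and $8e_i<1/3$, we have $100/\vartheta\le Q^{e_i+2/\sqrt{\log P}}$. Also $Q^\ell\le PP'\sqrt{k'}$. Therefore
\[
(100/\vartheta)^\ell\le P'^{\,e_i+3/\sqrt{\log P}}k'^{1/6}.
\]
On $\mc T_{i'}$ we have $Z_{\mc J',k'}\le P'^{-e_{i'}}k'^{1/3}$. So the integral of $Z_{\mc J',k'}Y_{\mc J',k'}$ over the $t\in\mc T_{i'}$ exceptional for $(\mc J,k)$ is
\[
\ll P'^{\,e_i-e_{i'}+3/\sqrt{\log P}}\le\exp\big(-10^{-4}i'^{-2}\exp(2^{i'})\big).
\]
The number of choices of $\mc J,k,\mc J',k'$, and the factor $\log P'$ in \eqref{ZY}, are $\exp(O(2^{i'}))$. This proves \eqref{Ti}. By \eqref{extract}, the sets $\mc T_i$ together contribute $O(2^{-i_0})$ to \eqref{goal}.

\subsection{The terminal set}
For $1$-separated points $t_1,\dots,t_J\in[-X,X]$, the mean value and Hal\'asz--Montgomery inequalities \cite[Theorems 9.4 and 9.6]{IK} give
\begin{equation}\label{HM}
\sum_{l\le J}\Big|\sum_{n\le N}a_nn^{-it_l}\Big|^2\ll\big(N+\min(X,J\sqrt X)\big)\log(NX)\sum_n|a_n|^2.
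\end{equation}
If $t$ is exceptional for a terminal pair, then $|\widehat v_l(t)|^2\ge P^{-0.003}$ for some $l$. Apply \eqref{HM} to $\widehat v_l^{\,\ell}$ with $\ell=\lceil\log X/\log P\rceil\le P^{1/10}$. This polynomial has length at most $(2P)^\ell$, and its squared coefficients sum to at most $\ell!/|\mc J|^\ell$. So any $1$-separated set of such $t$ has $O(X^{1/5})$ elements. There are $X^{o(1)}$ choices of $\mc J$ and $l$, so $\mc T_*$ meets at most $X^{1/4}$ intervals $[n,n+1)$.

The Vinogradov--Korobov zero-free region and Siegel's theorem give
\[
\sum_{p\le P,\ p\equiv a\bmod4q}p^{-it}\ll\frac P{\log^{20}X}
\]
for $\exp((\log X)^{0.7})\le P\le X$ and $\log^{20}X\le|t|\le X$. For these $t$ and a bin in range $*$, the mean of $\psi(pm)p^{-it}$ over $p\in\mc J$ is thus $O(\log^{-10}X)$, uniformly in $m$. Splitting $m$ into classes modulo $q$ and using \eqref{HM}, we find that the integral of $|G_{\mc J}|^2$ over these $t\in\mc T_*$ is $O(qL^2\log^{-19}X)$. With \eqref{extract} for range $*$, this proves \eqref{goal}, and hence Theorem \ref{twist}. \qed

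\section{Mean value and sieve estimates}\label{sec5}

\subsection{Proof of Lemma \ref{mean}}
Replace $q$ by $4q$. Let $\psi^*(n)$ be the mean of $\psi(tn)$ over the units $t\bmod q$ with $t\equiv1\bmod4$. Put $y_0=\exp((\log X)^{9/10})$, and let $p_m$ be the larger of $y_0$ and the largest prime factor of $m$. All but $O(X/\log^{100}X)$ integers up to $4X$ have the form $mp$ with $p>p_m$. Summing over $p$ by the Siegel--Walfisz theorem gives the formula in (b), with
\[
\varrho(u)=\sum_{m\in\E_0,\ mp_m<u}\frac{\psi^*(m)}{2m\log(u/m)}.
\]
The continuous part of the variation is $\ll\sum_{m\le4X/y_0}1/(m\log^2(X/m))$. The jumps contribute $\ll1/\log y_0+\sum_{p>y_0}1/(p\log p)$. Both are $O(1/\log y_0)$, proving (b).

The same decomposition for $\E$ lets us replace $\psi$ by $\psi^*$ in (a). For $n\in\E$ we have $\psi^*(n)=\psi^*(u)$, where $u$ is the part of $n$ composed of primes dividing $q$. Under $\delta$, each such $u\in\E$ has probability $c_q/u$, where $c_q\gg1/\log\log X$. Landau's theorem has relative error $O(1/\log X)$. So inclusion--exclusion over the primes dividing $q$ shows that, for $u\le\exp\sqrt{\log X}$, the number of $n\in\E$ up to $X$ with this part $u$ is
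\[
\big(c_q+O((\log X)^{-1/3})\big)N(X)/u.
\]
These $u$ have total probability $1-o(1)$ under $\delta$, since $\log u$ has mean $O(\log q)$. This proves (a). \qed

\subsection{Proof of Lemma \ref{sieve}}
Let $q_0\in\{1,q\}$. Fix a class $a\bmod q_0$ and distinct $h_1,\dots,h_\ell\ll L$, and put $\Delta=\prod_{i<j}(h_i-h_j)$. For primes $p\le z=x^{1/(20\ell)}$ with $p\equiv3\bmod4$ and $p\nmid q_0$, remove the $n$ for which $p\,\|\,n+h_i$ for some $i$. The density $g(p)$ removed is at most $\ell/p$, and equals $\ell(1/p-1/p^2)$ if $p\nmid\Delta$. We may assume that $g(p)<1$.

Use Selberg's sieve with weights supported up to $R=x^{1/10}$. Since $\sum_pg(p)\log p\le\frac12\log R$, Markov's inequality shows that Selberg's denominator is at least $\frac12\prod_p(1-g(p))^{-1}$. The remainder is $O(R^6)$. By Mertens' theorem, among the $n\equiv a\bmod q_0$ in our range, the proportion with all $n+h_i\in\E$ is at most
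\begin{equation}\label{selberg}
\Big(\frac{C\sqrt\ell}L\prod_{p\mid q_0\Delta,\ p\equiv3\,(4)}\Big(1+\frac1p\Big)\Big)^\ell
\end{equation}
for large $x$, with $C$ absolute.

The product $\prod_{p\mid\Delta}(1+1/p)$ has bounded moments as $\mathbf h$ varies. So \eqref{selberg} with $q_0=1$ shows that $|\E\cap(y,y+HL]|$ has bounded moments, and that any set of $o(L^\ell)$ tuples $\mathbf h$ contributes $o(1)$. As $q$ is rich, we may therefore discard the tuples with $\prod_{p\mid\Delta,\,p\nmid q}(1+1/p)>2$.

Call $n$ \emph{bad} if it is divisible by $p^\nu$ for some $p^\nu\|q$ with $\nu\ge1$ and $p\equiv3\bmod4$, or by $2^{\nu-1}$ where $2^\nu\|q$. The bad classes have $\delta$-measure $o(1)$, again because $q$ is rich. By Lemma \ref{mean}(a) and Cauchy--Schwarz, tuples containing a bad element contribute $o(1)$. Every other $n\in\E$ has
\[
\beta_q(n)=2\prod_{p\mid q,\ p\equiv3\,(4)}(1+1/p).
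\]
The lemma now follows from \eqref{selberg} with $q_0=q$. \qed

\begin{thebibliography}{99}
\bibitem{DDNS} C. David, L. Devin, J. Nam and J. Schlitt, \emph{Lemke Oliver and Soundararajan bias for consecutive sums of two squares}, Math. Ann. 384 (2022).
\bibitem{Fr} T. Freiberg, \emph{On the $k$-tuples conjecture for sums of two squares}, arXiv:2612.49952.
\bibitem{FKR} T. Freiberg, P. Kurlberg and L. Rosenzweig, \emph{Poisson distribution for gaps between sums of two squares and level spacings for toral point scatterers}, Commun. Number Theory Phys. 11 (2017).
\bibitem{He} J. Heimrath, \emph{Poisson statistics for values of binary quadratic forms in short intervals}, arXiv:2611.32160.
\bibitem{Hi} A. Hildebrand, \emph{On Wirsing's mean value theorem for multiplicative functions}, Bull. London Math. Soc. 18 (1986).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.
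\bibitem{KK1} N. Kimmel and V. Kuperberg, \emph{Consecutive runs of sums of two squares}, J. Number Theory (2024); arXiv:2306.12855.
\bibitem{KK2} N. Kimmel and V. Kuperberg, \emph{Positive density for consecutive runs of sums of two squares}, J. Inst. Math. Jussieu 24 (2025); arXiv:2406.04174.
\bibitem{La} C. F. Lau, \emph{Residue class patterns of consecutive primes}, arXiv:2409.12819.
\bibitem{LOS} R. J. Lemke Oliver and K. Soundararajan, \emph{Unexpected biases in the distribution of consecutive primes}, Proc. Natl. Acad. Sci. USA 113 (2016).
\bibitem{MT} H. Maier and G. Tenenbaum, \emph{On the set of divisors of an integer}, Invent. Math. 76 (1984).
\bibitem{MR1} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem{MR2} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals II}, arXiv:2007.04290.
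\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015).
\bibitem{Ma} J. Maynard, \emph{Dense clusters of primes in subsets}, Compos. Math. 152 (2016).
\bibitem{Mo} A. Montanari, \emph{Estimating random variables from random sparse observations}, Eur. Trans. Telecommun. 19 (2008).
\bibitem{OA} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint (2026), github.com/openai/math.
\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA (2012).
\bibitem{Sh} D. K. L. Shiu, \emph{Strings of congruent primes}, J. London Math. Soc. 61 (2000).
\bibitem{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{The structure of correlations of multiplicative functions at almost all scales, with applications to the Chowla and Elliott conjectures}, Algebra Number Theory 13 (2019).
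\bibitem{Wa} M. N. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.
\end{thebibliography}

\end{document}
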